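\documentclass{amsproc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fT}{\mathfrak T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[The Essential Spectrum of Ideal Flows in a Container]{Operators of Toeplitz Type and the Essential Spectrum of Ideal Flows in a Container}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the essential spectral radius, and the moduli of all points of the essential spectrum, of the linearized Euler evolution in the energy space of a smooth compact domain with impermeable boundary. On a torus the radius is given by Vishik's formula, through the Lyapunov exponent of a system of ordinary differential equations. In the presence of a boundary a second exponent enters, which belongs to a cocycle of operators on the half-line. It is dominated by the first exponent in two dimensions, but not in three: Vishik's formula fails for explicit steady flows in a solid torus, and for Poiseuille flow in a pipe rotating at any non-zero rate. For columnar flows we compute both exponents and obtain a necessary and sufficient condition for essential instability. The proofs use operators of Toeplitz type associated with the Leray projection, described by a principal symbol and an operator-valued limit family.
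\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Geometric optics detects instabilities of an ideal incompressible fluid by following short wave packets along particle paths. For general steady flows this method was developed by Friedlander and Vishik \cite{FV} and by Lifschitz and Hameiri \cite{LH}. Vishik \cite{Vi} proved that on a torus it misses no short-wave growth: the growth rate of the wave packets determines the essential spectral radius of the linearized evolution. Shvydkoy and Vishik \cite{SV} treated Sobolev norms, Shvydkoy \cite{Sh} described the essential spectrum for a general class of advective equations, and Shvydkoy and Friedlander \cite{SF} showed that viscous eigenvalues converge to inviscid ones beyond the same threshold. All these theorems concern periodic flows. In this paper we solve the problem of the essential spectral radius, in the energy norm, for a fluid enclosed by walls.

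We begin by recalling the periodic result. The Euler equations linearized at a steady flow $U$ read
\begin{equation}\label{eq:euler}
 \partial_tv=Lv:=-P\big(U\cdot\nabla v+DU\,v\big),
\end{equation}
where $P$ is the Leray projection onto the divergence-free fields in $L^2$. They generate a group $G(t)$. A wave packet with position $x$, wave vector $\xi$ and amplitude $b\perp\xi$ obeys
\begin{equation}\label{eq:bas}
 \dot x=U(x),\qquad \dot\xi=-DU(x)^T\xi,\qquad
 \dot b=-DU(x)b+2\,\frac{\xi\cdot DU(x)b}{|\xi|^2}\,\xi .
\end{equation}
If $\mu$ is the maximal exponential growth rate of $b$, then Vishik's formula for the essential spectral radius is
\begin{equation}\label{eq:vishik}
 r_e(G(t))=e^{t\mu},\qquad t\ge0.
\end{equation}

In a container, wave packets supported away from the wall still give the inequality $\ge$ in \eqref{eq:vishik}. The proof of the reverse inequality writes $G(t)$, up to a compact operator, as a pseudodifferential operator composed with the flow. This representation is not available at a wall, and to our knowledge it has remained open whether \eqref{eq:vishik} holds there. We show that it does not. The correct formula, proved in Theorem \ref{thm:main}, is
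\begin{equation}\label{eq:new}
 r_e(G(t))=e^{t\max(\mu,\mu_\partial)},\qquad t\ge0,
\end{equation}
where $\mu_\partial$ is the growth rate of an evolution equation on the half-line, posed along the particle paths in the wall. The same theorem gives the essential norm of $G(t)$ and the moduli of all points of its essential spectrum.

In two dimensions $\mu_\partial\le\mu$. In three dimensions the wall can dominate. For a columnar flow $U=r\Omega(r)e_\theta+W(r)e_z$ put
\begin{equation}\label{eq:Xi}
 \Xi=r\Omega\Omega'\,\big(r\Omega'(2\Omega+r\Omega')+W'^2\big).
\end{equation}
The condition $\mu>0$ means that $\Xi<0$ somewhere, which is the criterion of Leibovich and Stewartson \cite{LS}. We prove that $\mu_\partial>0$ if and only if
\begin{equation}\label{eq:wallcrit}
 4\,\Xi<\Omega^2W'^2\qquad\text{on one of the walls}.
\end{equation}
Thus Poiseuille flow in a rotating periodic pipe has $\mu=0$ and $\mu_\partial>0$. We also show that it has infinitely many unstable eigenvalues. Finally, we give explicit steady flows in bounded domains of $\R^3$ for which $\mu$ is arbitrarily small and $\mu_\partial>1/6$.

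The method resembles the scheme by which Seiler \cite{Se2} inverts parameter-dependent operators compressed by projections that do not depend on the parameter. He enlarges the calculus until it contains the projections. The principal symbol then no longer suffices and is supplemented by an operator-valued limit family, the two being linked by an angular symbol. Following \cite{Se1}, each symbol is afterwards restricted to the range of the corresponding symbol of the projection. We take over the Toeplitz viewpoint and the terminology of \cite{Se2}. Our projection is $P$, and our large parameter is a magnification factor or a wave number. This viewpoint applies because $G(t)^*G(t)$ turns out to be an operator of Toeplitz type.

The work closest to our examples is that of Maslowe and Stewartson \cite{MS}. Following Pedley \cite{Pe}, they studied rotating Poiseuille flow, and by computation and formal asymptotics they found short unstable waves at the wall. The half-line equation in Section \ref{sec:col} is that of stratified Couette flow, whose analysis by Macdonald functions is classical; see Kuo \cite{Ku}. The interior modes of \cite{LS} were constructed rigorously by Albritton and O\.za\'nski \cite{AO}. On the operator side, Theorem \ref{thm:limit} is an instance of Simonenko's local principle \cite{Si}, and it is closely related to the norm estimates for Boutet de Monvel's algebra in \cite{RS}. We include a direct proof. The passage to Lagrangian variables in Section \ref{sec:group} is in the spirit of Ebin, Misio{\l}ek and Preston \cite{EMP}.

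\section{Notation and basic objects}\label{sec:notation}

Throughout, $d\ge2$ and $M$ is the closure of a relatively compact domain with smooth non-empty boundary in $\R^d/\Gamma$, where $\Gamma$ is a discrete group of translations. This includes bounded domains of $\R^d$ and periodic pipes. The inner unit normal is $n=n(x)$. The dot product is bilinear, and $a\otimes b$ is the matrix $v\mapsto(b\cdot v)a$.

For a bounded operator $A$ on a Hilbert space, $\|A\|_e$, $\spec_eA$ and $r_e(A)$ denote the norm, spectrum and spectral radius modulo compact operators. Note that $\|Af_j\|\le\|A\|_e\|f_j\|+o(1)$ if $f_j\to0$ weakly.

\subsection{The Leray projection and its models}

Let $H$ be the orthogonal complement of $\nabla H^1(M)$ in $L^2(M,\C^d)$ and let $P$ be the orthogonal projection onto $H$. For $x\in M$ put $D_x=\R^d$ if $x$ is an interior point, and $D_x=\{X: X\cdot n(x)>0\}$ otherwise. Let $P_x$ be the orthogonal projection of $L^2(D_x,\C^d)$ onto the complement of $\nabla C_c^\infty(\overline{D_x})$. We set
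$$\cX=M\times(\R^d\setminus\{0\}),\qquad
 \cX_\partial=\{(x,\eta): x\in\partial M,\ 0\ne\eta\perp n(x)\}.$$

For interior $x$, the operator $P_x$ is the Fourier multiplier $P_\xi=1-\xi\otimes\xi/|\xi|^2$, with range $\xi^\perp\subset\C^d$. For $(x,\eta)\in\cX_\partial$ we write $y=X\cdot n$ and
$$\nabla_\eta=i\eta+n\,\partial_y:\ H^1(\R_+)\longrightarrow L^2(\R_+,\C^d).$$
This operator is bounded from below. Hence the orthogonal projection $P_{x,\eta}$ onto the complement of its range,
$$H_{x,\eta}=\big\{a\in L^2(\R_+,\C^d):\ i\eta\cdot a+\partial_y(n\cdot a)=0,\ n\cdot a(0)=0\big\},$$
depends norm-continuously on $(x,\eta)$. The tangential Fourier transform turns $P_x$ into the direct integral of the $P_{x,\eta}$.

\subsection{The Euler group and two cocycles}\label{sec:group}

Let $U$ be a smooth real divergence-free field on $M$ that is tangent to $\partial M$. It need not solve the Euler equations, although all our examples do. Denote its flow by $\varphi_t$, and put $F_t=D\varphi_t$ and $g_t=F_t^TF_t$. The push-forward
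$$(\Phi_tw)(\varphi_t(x))=F_t(x)w(x)$$
satisfies $(\Phi_tw,\nabla q)=(w,\nabla(q\circ\varphi_t))$. It is therefore a strongly continuous group on $H$. On smooth fields, which form a core, its generator is $v\mapsto DU\,v-U\cdot\nabla v$. Adding the bounded operator $-2P\,DU$ gives the operator $L$ of \eqref{eq:euler}. Thus
\begin{equation}\label{eq:GE}
 G(t)=\Phi_tE_t,\qquad \dot E_t=-2\,\Phi_t^{-1}P\,DU\,\Phi_tE_t,\qquad E_0=1.
\end{equation}
A change of variables gives $\Phi_t^*\Phi_t=Pg_tP$ and $\Phi_t^*P\,DU\,\Phi_t=PF_t^T\dot F_tP$ on $H$. Consequently
\begin{equation}\label{eq:lagr}
 \dot E_t=-2\,(Pg_tP)^{-1}(PF_t^T\dot F_tP)\,E_t,\qquad
 G(t)^*G(t)=E_t^*(Pg_tP)E_t,
\end{equation}
the inverse being taken on the range of $P$. The coefficient of this differential equation is norm-continuous in $t$.

We repeat this construction along a single path $x(t)=\varphi_t(x)$, writing $\Lambda(t)=DU(x(t))$ and $F_t=F_t(x)$. For $(x,\xi)\in\cX$ put $\xi(t)=F_t^{-T}\xi$ and let $\Phi_t(x,\xi)=F_t:\xi^\perp\to\xi(t)^\perp$. For $(x,\eta)\in\cX_\partial$ put $n(t)=n(x(t))$, and define $\rho_t>0$, $c_t\in\R$ and $\eta(t)\perp n(t)$ by
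$$F_t^Tn(t)=\rho_t\,n,\qquad F_t^T\eta(t)=\eta+c_t\,n.$$
Then let
\begin{equation}\label{eq:Phiwall}
 \big(\Phi_t(x,\eta)a\big)(y)=\rho_t^{-1/2}e^{-ic_ty/\rho_t}F_t\,a(y/\rho_t).
\end{equation}
Up to the factor $\rho_t^{-1/2}$, this describes the push-forward of $a(y)e^{i\eta\cdot X}$ by the linear map $F_t$. It maps $H_{x,\eta}$ onto $H_{x(t),\eta(t)}$, and $\|\Phi_t(x,\eta)a\|^2=(g_t(x)a,a)$.

\begin{definition}\label{def:cocycles}
The operators
$$B_t(x,\xi):\xi^\perp\to\xi(t)^\perp,\qquad \cB_t(x,\eta):H_{x,\eta}\to H_{x(t),\eta(t)}$$
are defined as $G(t)$ is in \eqref{eq:GE}, with $DU$ replaced by $\Lambda(t)$, with $\Phi_t$ replaced by $\Phi_t(x,\xi)$ or $\Phi_t(x,\eta)$, and with $P$ replaced by $P_{\xi(t)}$ or $P_{x(t),\eta(t)}$.
\end{definition}

Both formulas \eqref{eq:lagr} hold for these operators, with the matrices evaluated at $x$ and with $P_\xi$ or $P_{x,\eta}$ in place of $P$. By uniqueness of solutions, $B_t$ and $\cB_t$ are cocycles over the flows on $\cX$ and $\cX_\partial$. Differentiation shows that $B_t$ is the solution operator of \eqref{eq:bas}. In the same way $\dot\rho_t=\alpha\rho_t$ and $\dot c_t=\beta\rho_t$ with
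$$\alpha=n(t)\cdot\Lambda(t)n(t),\qquad \beta=\eta(t)\cdot\big(\Lambda(t)+\Lambda(t)^T\big)n(t),$$
and $\cB_t$ is the solution operator of the \emph{wall equation}
\begin{equation}\label{eq:wall}
 \partial_tb+\alpha\big(y\partial_y+\tfrac12\big)b+i\beta y\,b+\Lambda b+\nabla_{\eta(t)}q=0,
 \qquad b(t)\in H_{x(t),\eta(t)}.
\end{equation}
By submultiplicativity the limits
$$\mu=\lim_{t\to\infty}\frac1t\log\sup_{\cX}|B_t|,\qquad
 \mu_\partial=\lim_{t\to\infty}\frac1t\log\sup_{\cX_\partial}\|\cB_t\|$$
exist and equal the corresponding infima over $t>0$.

\section{A calculus containing the Leray projection}\label{sec:calc}

Let $\fA$ be the $C^*$-algebra of operators on $L^2(M,\C^d)$ generated by $P$ and the multiplications by continuous matrix functions. Finite sums of products of these generators are called \emph{elementary}.

\begin{lemma}\label{lem:comm}
For $A\in\fA$ and scalar $\phi\in C(M)$ the commutator $[A,\phi]$ is compact.
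\end{lemma}
\begin{proof}
We may assume that $A=P$ and that $\phi$ is smooth and real. Write $(1-P)f=\nabla q$ with $\int q=0$. Then $P\phi(1-P)f=-P(q\nabla\phi)$, so $P\phi(1-P)$ is compact by Rellich's theorem. Its adjoint $(1-P)\phi P$ is compact as well, and $[P,\phi]$ is the difference of the two.
\end{proof}

\subsection{The limit family}

Fix $x\in M$. Choose a volume-preserving chart $\chi$ from a neighbourhood $O$ of $x$ in $M$ onto the intersection of $\overline{D_x}$ with a ball about $0$, such that $\chi(x)=0$ and $D\chi(x)=1$. At a boundary point it is obtained by subtracting the function whose graph is $\partial M$. Take a smooth $\psi:M\to[0,1]$ with compact support in $O$ and $\psi=1$ near $x$. Put
$$Jf=(\psi f)\circ\chi^{-1},\qquad (Z_\tau f)(X)=\tau^{-d/2}(Jf)(X/\tau),\qquad\tau\ge1,$$
where $Jf$ is extended by zero to $D_x$.

A bounded sequence $(f_j)$ in $L^2$ \emph{concentrates at $x$} if it tends to zero in $L^2$ outside every neighbourhood of $x$. Then $f_j\to0$ weakly and $\|Jf_j\|=\|f_j\|+o(1)$. By Lemma \ref{lem:comm}, $(Af_j)$ concentrates at $x$ for every $A\in\fA$.

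\begin{lemma}\label{lem:freeze}
If $(f_j)$ concentrates at $x$, then $JPf_j-P_xJf_j\to0$.
\end{lemma}
\begin{proof}
Write $f_j=v_j+\nabla q_j$ with $v_j=Pf_j$ and $\int q_j=0$. Both summands concentrate at $x$, and $q_j\to0$ in $L^2$ by Rellich's theorem. Since $D\chi(x)=1$, the chain rule gives $J\nabla q_j-\nabla(Jq_j)\to0$. Hence $P_xJ\nabla q_j\to0$.

Next let $p\in C_c^\infty(\overline{D_x})$ with $\|\nabla p\|\le1$. Put $\tilde p=(p-c)\circ\chi$, where $c$ is the mean of $p$ over $\chi(O)$. Then $\|\tilde p\|_{H^1(O)}\le C$, and
$$(Jv_j,\nabla p)=(v_j,\nabla(\psi\tilde p))-(v_j,\tilde p\,\nabla\psi)
 +\big(v_j,\psi(D\chi^{-T}-1)\nabla\tilde p\big).$$
The first term vanishes. The other two tend to zero uniformly in $p$, because $\nabla\psi$ and $D\chi^{-T}-1$ vanish at $x$. Thus $(1-P_x)Jv_j\to0$, and the claim follows.
\end{proof}

\begin{theorem}\label{thm:limit}
For $A\in\fA$ and $x\in M$ the strong limit $A_x=\lim_{\tau\to\infty}Z_\tau AZ_\tau^*$ exists. The map $A\mapsto A_x$ is a $*$-homomorphism that sends $P$ to $P_x$ and a matrix function $a$ to $a(x)$. Moreover,
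$$\|A\|_e=\sup_{x\in M}\|A_x\|.$$
\end{theorem}

We call $(A_x)_{x\in M}$ the \emph{limit family} of $A$.

\begin{proof}
Let $A$ be elementary, and define $A_x$ provisionally by substituting $P_x$ and $a(x)$ in an expression for $A$. By Lemma \ref{lem:freeze} and induction,
\begin{equation}\label{eq:freeze}
 JAf_j-A_xJf_j\to0\qquad\text{if $(f_j)$ concentrates at $x$}.
\end{equation}
For $u\in L^2(D_x,\C^d)$ the family $Z_\tau^*u$ concentrates at $x$, and $Z_\tau Z_\tau^*u\to u$. Since $A_x$ commutes with dilations, \eqref{eq:freeze} yields $Z_\tau AZ_\tau^*u\to A_xu$. So $A_x$ depends only on $A$. As $Z_\tau^*u\to0$ weakly, we also get $\|A_x\|\le\|A\|_e$. By continuity these statements, including \eqref{eq:freeze}, extend to $\fA$.

Now let $c>\sup_x\|A_x\|$. Every $x$ has a neighbourhood such that $\|Af\|\le c\|f\|$ for all $f$ supported in it. Otherwise there would be a normalized sequence concentrating at $x$ with $\|Af_j\|>c$, contradicting \eqref{eq:freeze}. Choose a finite family of real continuous functions $\phi_k$, supported in such neighbourhoods, with $\sum\phi_k^2=1$. By Lemma \ref{lem:comm}, $A-\sum\phi_kA\phi_k$ is compact. Since
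$$\Big|\sum_k(\phi_kA\phi_kf,g)\Big|\le c\sum_k\|\phi_kf\|\,\|\phi_kg\|\le c\|f\|\,\|g\|,$$
we obtain $\|A\|_e\le c$.
\end{proof}

\subsection{Principal symbol and wall symbol}

For elementary $A$, define $\sigma_1(A)(x,\xi)$ on $\cX$ by substituting $P_\xi$ and $a(x)$. Define $\sigma_2(A)(x,\eta)$ on $\cX_\partial$ by substituting $P_{x,\eta}$ and $a(x)$. These functions are norm-continuous. They are the Fourier decompositions of $A_x$ for interior points and for boundary points, respectively. Hence they depend only on $A$ and extend to $*$-homomorphisms on $\fA$ with norm-continuous values. Theorem \ref{thm:limit} becomes
\begin{equation}\label{eq:norm}
 \|A\|_e=\max\Big\{\sup_{\cX}|\sigma_1(A)|,\ \sup_{\cX_\partial}\|\sigma_2(A)\|\Big\}.
\end{equation}

The restriction of $\sigma_1$ to the lines $\eta+\R n$ links the two symbols. It plays the role of the angular symbol in \cite{Se2}.

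\begin{lemma}\label{lem:angular}
For $A\in\fA$ and $(x,\eta)\in\cX_\partial$,
$$\|\sigma_2(A)(x,\eta)\|_e\le\sup_{\tau\in\R}|\sigma_1(A)(x,\eta+\tau n)|.$$
\end{lemma}
\begin{proof}
Let $Q$ be the Fourier multiplier $\tau\mapsto P_{\eta+\tau n}$ on $L^2(\R,\C^d)$, and let $1_+$ be the indicator function of $\R_+$. The operator $Q$ is a constant matrix plus convolution with a kernel equal to $C_\pm e^{-|\eta||y|}$ for $\pm y>0$. So $[Q,1_+]$ has finite rank.

For $f$ supported in $\R_+$, the field $1_+(f-Qf)$ lies in the range of $\nabla_\eta$. The field $1_+Qf$ lies in $H_{x,\eta}$ once we correct its normal trace by a multiple of $\nabla_\eta e^{-|\eta|y}$. Thus $P_{x,\eta}-1_+Q1_+$ has rank at most one.

It follows that, for elementary $A$, the operator $\sigma_2(A)(x,\eta)$ differs by an operator of finite rank from the compression of the multiplier $\sigma_1(A)(x,\eta+\tau n)$. This proves the estimate for elementary $A$, and hence for all $A$.
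\end{proof}

\subsection{Operators of Toeplitz type}

We regard $\fT=P\fA P$ as a unital $C^*$-algebra of operators on $H$. The symbols of $A\in\fT$ act on the ranges $\xi^\perp$ and $H_{x,\eta}$ of the symbols of $P$. Let $\mathcal H$ be the Hilbert direct sum of all these spaces, indexed by the set $\cX\sqcup\cX_\partial$. Let $\sigma(A)$ be the diagonal operator on $\mathcal H$ formed by $\sigma_1(A)$ and $\sigma_2(A)$. Then \eqref{eq:norm} gives the following.

\begin{corollary}\label{cor:toeplitz}
The map $\sigma$ induces an isometric unital $*$-homomorphism on the image of $\fT$ in the Calkin algebra of $H$. In particular, a self-adjoint $A\in\fT$ is non-negative modulo compact operators if and only if $\sigma(A)\ge0$.
\end{corollary}

\section{The essential spectrum of the Euler group}\label{sec:main}

The two cocycles define a group $\mathbf B_t$ of weighted shifts on $\mathcal H$. The moduli of its spectral values are the exponentials of the points of the dichotomy spectrum of the cocycles; cf.\ \cite{CL}.

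The group $G(t)$ does not belong to $\fT$. We therefore use a criterion for hyperbolicity that involves only the operators $G(t)^*G(t)$. It is a variant of Hedlund's characterization of uniformly expansive operators \cite{He}.

\begin{lemma}\label{lem:hyp}
Let $T$ be an invertible element of a unital $C^*$-algebra, and put $Q_k=(T^k)^*T^k$ for $k\in\Z$. The spectrum of $T$ misses the unit circle if and only if, for some $k\ge1$,
$$Q_k+Q_{-k}\ge3\qquad\text{and}\qquad Q_k^{-1}+Q_{-k}^{-1}\ge3.$$
\end{lemma}
\begin{proof}
We may assume that $T$ acts on a Hilbert space. The second inequality is the first one for $T^*$. If $|\zeta|=1$, $\|v_j\|=1$ and $(T-\zeta)v_j\to0$, then $((Q_k+Q_{-k})v_j,v_j)\to2$. So the two inequalities imply that $T-\zeta$ and its adjoint are bounded from below.

Conversely, suppose that the spectrum misses the circle. Decompose $v=v_++v_-$ according to the spectrum outside and inside it. For large $k$ we have $\|T^{\pm k}v_\pm\|\ge4\|v_\pm\|$ and $\|T^{\pm k}v_\mp\|\le\|v_\mp\|$. Hence $\|T^kv\|+\|T^{-k}v\|\ge3\|v\|$, which gives the first inequality. The same argument applies to $T^*$.
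\end{proof}

\begin{theorem}\label{thm:main}
For every $t\in\R$ the following statements hold.
\begin{itemize}
\item[a$)$] $\|G(t)\|_e=\max\big\{\sup_{\cX}|B_t|,\ \sup_{\cX_\partial}\|\cB_t\|\big\}$. In particular, \eqref{eq:new} holds.
\item[b$)$] $\{|\zeta|:\zeta\in\spec_eG(t)\}=\{|\zeta|:\zeta\in\spec\mathbf B_t\}$.
\item[c$)$] $\|\cB_t(x,\eta)\|_e\le\sup_{\tau\in\R}|B_t(x,\eta+\tau n)|$ for all $(x,\eta)\in\cX_\partial$.
\end{itemize}
\end{theorem}
\begin{proof}
The operator $Pg_tP\in\fT$ is positive and invertible on $H$, so its inverse lies in $\fT$. Thus \eqref{eq:lagr} is a linear differential equation in $\fT$ with continuous coefficient. Hence $E_t$ and $G(t)^*G(t)$ belong to $\fT$.

Applying the homomorphisms $\sigma_1$ and $\sigma_2$ to \eqref{eq:lagr} produces the equations that define the two cocycles. Therefore
\begin{equation}\label{eq:symbG}
 B_t=\Phi_t(x,\xi)\,\sigma_1(E_t),\quad \cB_t=\Phi_t(x,\eta)\,\sigma_2(E_t),\quad
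 \sigma\big(G(t)^*G(t)\big)=\mathbf B_t^*\mathbf B_t.
\end{equation}
Now a) follows from \eqref{eq:norm} and the spectral radius formula, and c) follows from Lemma \ref{lem:angular}.

For b), let $\rho>0$. Apply Lemma \ref{lem:hyp} to the class of $G(t)/\rho$ in the Calkin algebra and to $\mathbf B_t/\rho$. The elements $Q_k$ in the two cases correspond under $\sigma$, by \eqref{eq:symbG}. Corollary \ref{cor:toeplitz} shows that the inequalities of the lemma hold in one case if and only if they hold in the other. So the circle $|\zeta|=\rho$ misses $\spec_eG(t)$ if and only if it misses $\spec\mathbf B_t$.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Flows for which the wall does not matter}

\begin{proposition}\label{prop:2d}
Assume that $d=2$, or that $DU$ is symmetric at every point of $\partial M$. Then $\mu_\partial\le\mu$, so that \eqref{eq:vishik} holds. If $d=2$, then $\|G(t)\|_e=\max_M|D\varphi_t|$.
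\end{proposition}
\begin{proof}
We have $2F_t^T\dot F_t=\dot g_t+F_t^T(\Lambda-\Lambda^T)F_t$, and the last matrix is real and antisymmetric. In the second case it vanishes for $x\in\partial M$.

If $d=2$, its compression to $\xi^\perp$ vanishes, since $\xi^\perp$ is spanned by a real vector. Its compression to $H_{x,\eta}$ vanishes too. Indeed, the elements of $H_{x,\eta}$ are the fields $un+iu'\eta/|\eta|^2$ with $u\in H^1_0(\R_+)$, and the sesquilinear form in question is a multiple of $\int(u_1\bar u_2)'\,dy=0$.

Let $x\in\partial M$, or let $x$ be arbitrary if $d=2$. On the level of symbols \eqref{eq:lagr} then says that $(Pg_tP)E_t$ is constant. Hence $B_t^*B_t=(P_\xi g_tP_\xi)^{-1}$ and $\cB_t^*\cB_t=(P_{x,\eta}g_tP_{x,\eta})^{-1}$. Both have norm at most $|g_t(x)^{-1}|$. The first attains this bound when $\xi$ is orthogonal to an eigenvector for the least eigenvalue of $g_t(x)$. Thus $\|\cB_t(x,\eta)\|\le\sup_\xi|B_t(x,\xi)|=|F_t(x)^{-1}|$. For $d=2$ the last number equals $|F_t(x)|$.
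\end{proof}

\subsection{Columnar flows}\label{sec:col}

Let $M=\{r_0\le r\le r_1\}\times\R/\ell\Z$ in cylindrical coordinates $(r,\theta,z)$, where $r_0\ge0$. The walls are $r=r_1$ and, if $r_0>0$, also $r=r_0$. Every smooth field
$$U=r\Omega(r)e_\theta+W(r)e_z$$
is a steady solution of the Euler equations. For a unit vector $\eta=\eta_\theta e_\theta+\eta_ze_z$ we put
\begin{gather*}
 s=r\Omega'e_\theta+W'e_z,\qquad S=s\cdot\eta,\\
 f=2\Omega\eta_z,\qquad h=(2\Omega+r\Omega')\eta_z-W'\eta_\theta,\qquad N=fh,
\end{gather*}
and $N_-=\max(-N,0)$.

We use Macdonald's theorem \cite[\S15.7]{Wa}: for real $\nu\ge0$, the principal branch of the Bessel function $K_\nu$ has finitely many non-real zeros, and it has at least one if and only if $\nu>3/2$. For $\nu>3/2$ let $\kappa(\nu)>0$ be the largest imaginary part of these zeros. Define
$$\gamma(S,N)=\begin{cases}
 \sqrt{N_-}&\text{if }S=0,\\
 |S|\,\kappa\big(\sqrt{1/4-N/S^2}\,\big)&\text{if }S\ne0\text{ and }N<-2S^2,\\
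 0&\text{otherwise.}\end{cases}$$

\begin{theorem}\label{thm:col}
For a columnar flow,
$$\mu=\max_{r,\eta:\ S=0}\sqrt{N_-},\qquad
 \mu_\partial=\sup_{r\text{ a wall},\ \eta}\gamma(S,N).$$
With $\Xi$ as in \eqref{eq:Xi}, we have $\mu>0$ if and only if $\Xi<0$ somewhere, and $\mu_\partial>0$ if and only if \eqref{eq:wallcrit} holds. If neither condition holds, then $r_e(G(t))=1$ for $t\ge0$.
\end{theorem}
\begin{proof}
(i) \emph{Reduction to an autonomous system.} We have $DU\,v=\Omega e_z\times v+v_rs$. Along a particle path the frame $(e_r,e_\theta,e_z)$ rotates with angular velocity $\Omega$. In this frame $F_t=1+t\,s\otimes e_r$, the vector $\eta$ is constant, and $\xi=\eta+\tau e_r$ evolves by $\dot\tau=-S$. After replacing $y$ by $-y$ at an outer wall, \eqref{eq:wall} becomes
\begin{equation}\label{eq:rot}
 Db+2\Omega e_z\times b+b_rs+(i\eta+e_r\partial_y)q=0,\qquad D=\partial_t+iSy,
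\end{equation}
on a half-line. On the whole line, the solutions $b(t)e^{i\tau(t)y}$ of \eqref{eq:rot} correspond to the solutions of \eqref{eq:bas}.

By the divergence condition we may write $b=ue_r+iu'\eta+u_\perp\,e_r\times\eta$. Then $\|b\|^2=\|u\|^2+\|u'\|^2+\|u_\perp\|^2$. The $\eta$-component of \eqref{eq:rot} gives $q=-Du'+i(S+2\Omega\eta_\theta)u$. Inserting this in the other two components yields
\begin{equation}\label{eq:tg}
 D(u-u'')=-fu_\perp,\qquad Du_\perp=hu,
\end{equation}
with $u(0)=0$ in the case of the half-line.

For each $(r,\eta)$ we thus have a group on the line, with norm $\sup_\tau|B_t(x,\eta+\tau e_r)|$. At a wall we also have a group on the half-line, with norm $\|\cB_t(x,\eta)\|$. These norms are continuous in $(r,\eta)$ by \eqref{eq:symbG}; on the axis we take the frame as a limit along a ray.

We claim that $\mu$ and $\mu_\partial$ are the suprema of the growth bounds of these groups. The inequality $\ge$ is clear. If $c$ exceeds the growth bound at one parameter value, then the norm at some time $t_0>0$ is less than $e^{ct_0}$. This persists in a neighbourhood, where the norms are consequently bounded by $Ce^{ct}$ for $t\ge0$. Compactness of the parameter set proves the claim. Here we use that the positive multiples of the vectors $\eta+\tau e_r$ are dense, and that $\|\cB_t(x,c\eta)\|$ is independent of $c>0$ by rescaling $y$.

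(ii) \emph{The line.} Put $\langle\tau\rangle=(1+\tau^2)^{1/2}$ and $Y=(\langle\tau\rangle u,u_\perp)$, so that $|Y|=|b|$. Then
$$\dot Y=\frac1{\langle\tau\rangle}\begin{pmatrix}S\tau/\langle\tau\rangle&-f\\ h&0\end{pmatrix}Y.$$
If $S=0$, the growth bound is $\sqrt{N_-}$. If $S\ne0$, then $\int_0^t\langle\tau-St'\rangle^{-1}dt'=O(\log t)$ uniformly in $\tau$, so the growth is at most polynomial. For each $r$ there is an $\eta$ with $S=0$, and the formula for $\mu$ follows.

(iii) \emph{The half-line.} If $S=0$, odd extension shows that the growth bound is again $\sqrt{N_-}$. Let $S\ne0$. By (ii) and Theorem \ref{thm:main}.c), the essential growth bound is at most zero. Hence the growth bound is positive only if the generator has an eigenvalue $\lambda$ with $\re\lambda>0$, and it is then the largest such real part \cite[Corollary IV.2.11]{EN}.

Changing the sign of $S$ if necessary, we work on $\R_+$. Put $w=y-i\lambda/S$ and $\nu^2=1/4-N/S^2$. Then $\im w$ is a non-zero constant, and the eigenvalue problem for \eqref{eq:tg} is
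\begin{equation}\label{eq:bessel}
 u''=\Big(1+\frac{\nu^2-1/4}{w^2}\Big)u,\qquad u\in H^1_0(\R_+),
\end{equation}
with $u_\perp=hu/(iSw)$. The square integrable solutions are the multiples of $\sqrt w\,K_\nu(w)$, and they decay exponentially. So $\lambda$ is an eigenvalue if and only if $K_\nu(-i\lambda/S)=0$.

For $\nu^2\le0$ there is no such eigenvalue, by Howard's argument \cite{Ho}. The function $k=u/\sqrt w$ satisfies $(wk')'=(w+\nu^2/w)k$. Multiplying by $\bar k$, integrating and taking imaginary parts gives $\int(|k'|^2+|k|^2-\nu^2|k/w|^2)\,dy=0$, so $k=0$.

For real $\nu$ the zeros of $K_\nu$ are symmetric under conjugation, and $\nu>3/2$ means $N<-2S^2$. This proves the formula for $\mu_\partial$.

(iv) \emph{The criteria.} If $s\ne0$ and $S=0$, then $N=2\Xi/|s|^2$. If $s=0$, then $\Xi=0$ and $N=f^2\ge0$. This gives the criterion for $\mu>0$.

Next, $\mu_\partial>0$ if and only if the quadratic form
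$$\tfrac12N+S^2=(r\Omega')^2\eta_\theta^2+W'(2r\Omega'-\Omega)\eta_\theta\eta_z
 +\big(\Omega(2\Omega+r\Omega')+W'^2\big)\eta_z^2$$
takes a negative value on a wall. The first coefficient is non-negative, and when it vanishes the last one is non-negative. So a negative value is taken if and only if the discriminant is positive. The discriminant equals $\Omega^2W'^2-4\Xi$.
\end{proof}

\begin{example}\label{ex:pipe}
Let $M$ be the pipe $r\le1$, let $\Omega\ne0$ be constant, and let $W'(1)\ne0$. This includes rotating Poiseuille flow, $W=W_0(1-r^2)$. Then $\Xi=0$, so $\mu=0<\mu_\partial$ and \eqref{eq:vishik} fails.

An explicit bound is obtained by choosing $(\eta_\theta,\eta_z)$ parallel to $(2\Omega^2+3W'^2,\ \Omega W')$, with $W'=W'(1)$. Then $N=-6S^2$ and $\nu=5/2$. The decaying solution of the equation in \eqref{eq:bessel} is $e^{-w}(1+3/w+3/w^2)$, with zeros $(-3\pm i\sqrt3)/2$. So the wall equation has an eigenvalue with real part
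\begin{equation}\label{eq:explicit}
 \frac{\sqrt3}{2}\,\frac{|\Omega|\,W'^2}{\sqrt{(2\Omega^2+3W'^2)^2+\Omega^2W'^2}}.
\end{equation}
\end{example}

\subsection{Eigenvalues for large wave numbers}

Let $M$ be the pipe $r\le1$ and $U$ a columnar flow. We show that the growth produced by the wall is realized by eigenvalues of $L$. The wave number now serves as the large parameter.

For $p=(m,k)\in\Z\times\frac{2\pi}{\ell}\Z$ let $L^2_p$ consist of the fields with cylindrical components $v(r)e^{i(m\theta+kz)}$, with squared norm $\int_0^1|v|^2r\,dr$. Put $H_p=H\cap L^2_p$. Let $\fA_0\subset\fA$ be the $C^*$-algebra generated by $P$ and the continuous matrix functions whose cylindrical components depend only on $r$. It leaves each $L^2_p$ invariant, and it contains $E_t$ by \eqref{eq:lagr}.

Fix $x\in\partial M$, a unit vector $\eta$, and a sequence $p_j=(m_j,k_j)$ with $\tau_j=|p_j|\to\infty$ and $p_j/\tau_j\to(\eta_\theta,\eta_z)$. Define isometries $Z_j:L^2_{p_j}\to L^2(\R_+,\C^3)$ by
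$$(Z_jv)(y)=(r/\tau_j)^{1/2}v(r),\qquad r=1-y/\tau_j,$$
for $y<\tau_j$, and by zero for $y\ge\tau_j$. We use the same notation for scalar functions.

\begin{lemma}\label{lem:modes}
Let $A\in\fA_0$.
\begin{itemize}
\item[a$)$] $Z_jAZ_j^*\to\sigma_2(A)(x,\eta)$ strongly.
\item[b$)$] If $v_j\in L^2_{p_j}$ and $Z_jv_j\to0$ weakly, then $\|Av_j\|\le c\|v_j\|+o(1)$ with $c=\sup_{\cX}|\sigma_1(A)|$.
\end{itemize}
\end{lemma}
\begin{proof}
Every bounded sequence $v_j\in L^2_{p_j}$ tends to zero weakly. Say that it concentrates at the wall if it tends to zero in $L^2(\{r<1-\delta\})$ for every $\delta>0$. By Lemma \ref{lem:comm} this property is preserved by $\fA_0$. We claim that such sequences satisfy
\begin{equation}\label{eq:modefreeze}
 Z_jAv_j-\sigma_2(A)(x,\eta)Z_jv_j\to0.
\end{equation}
This is clear for multiplication operators, so it suffices to treat $A=P$.

A scalar function $q=q(r)e^{i(m_j\theta+k_jz)}$ satisfies $\tau_j|q|\le|\nabla q|$. If it is supported in $r\ge1/2$, then
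\begin{equation}\label{eq:grad}
 \nabla_\eta(\tau_jZ_jq)=Z_j(\nabla q+\varepsilon_j\tau_jq),\quad
 \varepsilon_j=i\eta-\frac i{\tau_j}\Big(\frac{m_j}re_\theta+k_je_z\Big)+\frac{e_r}{2r\tau_j}.
\end{equation}
Here $|\varepsilon_j|\le2(1-r)+o(1)$ uniformly for $r\ge1/2$. Let $\psi(r)$, with $0\le\psi\le1$, be smooth, supported in $r>1/2$ and equal to $1$ near $r=1$.

Write $v_j=Pv_j+\nabla q_j$. Taking $q=\psi q_j$ in \eqref{eq:grad} shows that $P_{x,\eta}Z_j\nabla q_j\to0$. Next let $\|\tilde q\|_{H^1(\R_+)}\le1$, and define $q$ by $\tau_jZ_jq=\psi(1-y/\tau_j)\tilde q$. Since $Pv_j$ concentrates at the wall, \eqref{eq:grad} gives
$$(Z_jPv_j,\nabla_\eta\tilde q)=(Pv_j,\nabla q)+o(1)=o(1)$$
uniformly in $\tilde q$. Thus $(1-P_{x,\eta})Z_jPv_j\to0$, and \eqref{eq:modefreeze} follows. Taking $v_j=Z_j^*u$ proves a).

For b), choose continuous real functions $\phi_\delta,\tilde\phi_\delta$ of $r$ with $\phi_\delta^2+\tilde\phi_\delta^2=1$, such that $\phi_\delta=1$ for $1-r\le\delta$ and $\phi_\delta=0$ for $1-r\ge2\delta$. If $0\le\phi\le1$ is continuous and vanishes on the wall, then $\|A\phi\|_e\le c$ by \eqref{eq:norm}. Take such a $\phi$ equal to $1$ on the support of $\tilde\phi_\delta$. Together with Lemma \ref{lem:comm} this gives, for fixed $\delta$,
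$$\|Av_j\|^2\le\|A\phi_\delta v_j\|^2+c^2\|\tilde\phi_\delta v_j\|^2+o(1).$$
The inequality remains true if $\delta=\delta_j$ tends to zero sufficiently slowly, and we may assume $\tau_j\delta_j\to\infty$. Then $w_j=\phi_{\delta_j}v_j$ concentrates at the wall, and $Z_jw_j\to0$ weakly. By \eqref{eq:modefreeze} and Lemma \ref{lem:angular}, $\|Aw_j\|\le c\|w_j\|+o(1)$. This proves b).
\end{proof}

\begin{theorem}\label{thm:eigen}
Suppose that $\gamma=\gamma(S,N)>\mu$ for $r=1$ and the given $\eta$. Then for large $j$ the operator $L$ has an eigenvalue $\lambda_j$ with an eigenfunction in $H_{p_j}$, and $\re\lambda_j\to\gamma$. In particular, the flows of Example \ref{ex:pipe} have infinitely many linearly independent unstable modes.
\end{theorem}
\begin{proof}
Necessarily $S\ne0$. By the proof of Theorem \ref{thm:col}, the operator $\cB=\cB_1(x,\eta)$, written in the rotating frame, has an eigenvalue $\zeta_0$ with $|\zeta_0|=e^\gamma$. It is isolated in the spectrum, since $r_e(\cB)\le1$. Let $\Delta\subset\{|\zeta|>e^\mu\}$ be a small closed disc about $\zeta_0$ containing no other point of $\spec\cB$.

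Put $G_j=e^{i(m_j\Omega(1)+k_jW(1))}G(1)|_{H_{p_j}}$. By \eqref{eq:GE},
$$G_j=e^{-i(m_j(\Omega(r)-\Omega(1))+k_j(W(r)-W(1)))}\,(1+s\otimes e_r)E_1.$$
In the variable $y$ the first factor converges locally uniformly to $e^{iSy}$. So Lemma \ref{lem:modes}.a) and \eqref{eq:symbG} show that $Z_jG_jPZ_j^*\to\cB P_{x,\eta}$ strongly, and likewise for the adjoints.

We claim that $\zeta-G_j$ is bounded from below, uniformly for $\zeta\in\partial\Delta$ and large $j$. Otherwise, along a subsequence, there are unit vectors $v_j\in H_{p_j}$ and a point $\zeta\in\partial\Delta$ with $(\zeta-G_j)v_j\to0$. Every weak limit $u$ of $Z_jv_j$ satisfies $\zeta u=\cB P_{x,\eta}u$, and hence vanishes. Lemma \ref{lem:modes}.b), applied to $(G(l)^*G(l))^{1/2}$, now gives
$$|\zeta|^l=\lim_j\|G(l)v_j\|\le\sup_{\cX}|B_l|,\qquad l=1,2,\ldots$$
This contradicts $|\zeta|>e^\mu$.

Suppose that $\spec G_j$ misses $\Delta$ for infinitely many $j$. By the maximum principle, $(\zeta_0-G_j)^{-1}$ is then uniformly bounded along these $j$. But if $\cB u=\zeta_0u$ with $\|u\|=1$, then $v_j=PZ_j^*u$ satisfies $\|v_j\|\to1$ and $(\zeta_0-G_j)v_j\to0$. Hence $\spec G_j$ meets $\Delta$ for all large $j$.

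On $H_p$ the generator is the bounded operator
$$Lv=-P\big(i(m\Omega+kW)v+2\Omega e_z\times v\big)-P(v_rs).$$
The first term is skew-adjoint. The second is compact, because $(rv_r)'=-i(mv_\theta+krv_z)$ and $s(0)=0$. So the spectrum of $L|_{H_p}$ off the imaginary axis consists of eigenvalues. The spectral mapping theorem completes the proof, since $\Delta$ can be taken arbitrarily small.
\end{proof}

\subsection{Steady flows in a solid torus}

The failure of \eqref{eq:vishik} is not caused by periodicity. Let $(\varrho,\vartheta,z)$ be cylindrical coordinates in $\R^3$. For $R>2$ put
$$\varsigma=\frac{\varrho^2-R^2}{2R},\qquad r^2=\varsigma^2+z^2,\qquad M_R=\{r\le1\},$$
$$U_R=-\frac{Rz}{\varrho}\,e_\varrho+\frac R\varrho\sqrt{2-r^2}\,e_\vartheta+\varsigma\,e_z.$$
These fields belong to Solov'ev's family of equilibria \cite{So}. They are divergence-free, and along the flow $\dot\varsigma=-z$ and $\dot z=\varsigma$. So $r$ is conserved and $U_R$ is tangent to $\partial M_R$. Moreover,
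$$U_R\cdot\nabla U_R=-\Big(\frac{R\varsigma}\varrho+\frac{R^2(2-\varsigma^2)}{\varrho^3}\Big)e_\varrho-z\,e_z$$
is a gradient, since $\varsigma$ depends only on $\varrho$. Thus $U_R$ is a steady Euler flow in the solid torus $M_R$.

\begin{theorem}\label{thm:torus}
The exponents of $U_R$ satisfy
$$\limsup_{R\to\infty}\mu\le0,\qquad
 \liminf_{R\to\infty}\mu_\partial\ge\frac{\sqrt3}{2\sqrt{26}}>\frac16.$$
In particular, \eqref{eq:vishik} fails in $M_R\subset\R^3$ for all large $R$.
\end{theorem}
\begin{proof}
Use Cartesian coordinates centred at $(\varrho,\vartheta,z)=(R,0,0)$, with axes $e_1,e_2,e_3$ along $e_\varrho,e_\vartheta,e_z$. As $R\to\infty$, the domain and the field converge, smoothly on bounded sets, to the unit pipe about the $e_2$-axis and the columnar flow with $|\Omega|=1$ and $W=\sqrt{2-r^2}$. This flow has $W'(1)=-1$ and is covered by Example \ref{ex:pipe}.

By axial symmetry, the supremum of $|B_t|$ may be taken over points with $\vartheta=0$. For fixed $t$ it therefore converges to the supremum for the limit flow. Since $\mu\le t^{-1}\log\sup|B_t|$ for every $t>0$, and $\mu=0$ for the limit flow, the first assertion follows.

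Along the flow $\dot\vartheta=\sqrt{2-r^2}/(R+2\varsigma)$. So $\varphi_{2\pi}$ rotates each torus $r=\mathrm{const}$ about the symmetry axis by the angle
$$\Theta(r)=2\pi\sqrt{2-r^2}\big/\sqrt{R^2-4r^2}.$$
Let $\mathcal R$ be the rigid rotation by $\Theta(1)$. Let $x$ be the boundary point $(\varrho,\vartheta,z)=(R,0,1)$, where $n=-e_3$. Then
$$\mathcal R^{-1}F_{2\pi}(x)=1+a_R\,e_2\otimes n,\qquad a_R=-R\,\Theta'(1)\to2\pi.$$
By \eqref{eq:Phiwall} and \eqref{eq:symbG}, for every $0\ne\eta\perp n$,
$$\mathcal M_R(\eta):=\mathcal R^{-1}\cB_{2\pi}(x,\eta)
 =e^{-ia_R(\eta\cdot e_2)y}\,(1+a_R\,e_2\otimes n)\,\sigma_2(E_{2\pi})(x,\eta)$$
is an operator on $H_{x,\eta}$. By symmetry $\|\cB_{2\pi l}(x,\eta)\|=\|\mathcal M_R(\eta)^l\|$ for $l\ge1$. Hence its spectral radius is at most $e^{2\pi\mu_\partial}$.

For the limit flow the same formula holds with $a_\infty=2\pi$ and without $\mathcal R$. Choose $\eta$ as in Example \ref{ex:pipe}. By \eqref{eq:explicit}, $\mathcal M_\infty(\eta)$ has an eigenvalue of modulus $e^{2\pi\gamma_0}$ with $\gamma_0=\sqrt3/(2\sqrt{26})$. It is isolated, because $r_e(\mathcal M_\infty(\eta))\le1$.

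Put $\eta_R=2\pi\eta/a_R$, and extend all operators by zero to $L^2(\R_+,\C^3)$. The exponential factor in $\mathcal M_R(\eta_R)$ does not depend on $R$. The last factor solves \eqref{eq:lagr} with the projection $Q=P_{x,\eta_R}$. The coefficient of that equation,
$$-2\,(Qg_tQ+1-Q)^{-1}QF_t^T\dot F_tQ,$$
converges in norm, uniformly for $0\le t\le2\pi$. Therefore $\mathcal M_R(\eta_R)\to\mathcal M_\infty(\eta)$ in norm. An isolated point of the spectrum of a norm limit is a limit of spectral values. This gives $\liminf\mu_\partial\ge\gamma_0$.
\end{proof}

\end{document}
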